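\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,tikz-cd}
\usepackage[colorlinks,linktoc=page]{hyperref}

\title{Categorical Kac--Moody actions \\ on moduli spaces of objects on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator \Hom {Hom}
\DeclareMathOperator \RHom {RHom}
\DeclareMathOperator \End {End}
\DeclareMathOperator \Ext {Ext}
\DeclareMathOperator \Sym {Sym}
\DeclareMathOperator \Spec {Spec}
\DeclareMathOperator \Hilb {Hilb}
\DeclareMathOperator \QCoh {QCoh}
\DeclareMathOperator \cone {cone}
\DeclareMathOperator \rank {rank}
\DeclareMathOperator \topwt {top}
\DeclareMathOperator \imag {Im}
\newcommand \C {\mathbb C}
\newcommand \Z {\mathbb Z}
\newcommand \Q {\mathbb Q}
\renewcommand \O {\mathcal O}
\renewcommand \P {\mathbb P}
\newcommand \Gm {\mathbb G_m}
\newcommand \LL {\mathbb L}
\newcommand \TT {\mathbb T}
\newcommand \cA {\mathcal A}
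\newcommand \cC {\mathcal C}
\newcommand \cL {\mathcal L}
\newcommand \cP {\mathcal P}
\newcommand \cW {\mathcal W}
\newcommand \fM {\mathfrak M}
\newcommand \fN {\mathfrak N}
\newcommand \fS {\mathfrak S}
\newcommand \fX {\mathfrak X}
\newcommand \g {\mathfrak g}
\newcommand \sE {\mathsf E}
\newcommand \sF {\mathsf F}
\newcommand \bi {\mathbf i}
\newcommand \bj {\mathbf j}
\newcommand \red {\mathrm{red}}
\newcommand \id {\mathrm{id}}

\newtheorem*{mainthm*}{Main Theorem}
\newtheorem*{maincor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We show that any collection of Bridgeland stable spherical objects of the same phase on a K3 surface makes the corresponding Kac--Moody 2-category act on twisted derived categories of moduli spaces, with quasi-BPS categories standing in for the singular ones. This extends Addington and Takahashi's $\mathfrak{sl}_2$ action, categorifies Yoshioka's Lie algebra action, and removes the minimality hypothesis on which both depend. As a corollary, every configuration of smooth rational curves gives such an action on derived categories of Hilbert schemes of points.
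\end{abstract}

\section*{Introduction}

A spherical object $S$ on a K3 surface $X$ links moduli spaces of different dimensions: one modifies an object $G$ by taking the cone on a map $S \to G$. The cone is usually unstable. But if $G$ is a stable sheaf whose degree relative to a stable bundle $S$ is as small as possible, then stability survives, and Markman \cite{markman} and Yoshioka \cite{yoshioka1} worked out the resulting geometry. Under this minimality hypothesis, Nakajima \cite{nakajima} obtained an action of $\mathfrak{sl}_2$ on the homology of the moduli spaces, and Yoshioka \cite{yoshioka2} obtained actions of Lie algebras of finite and affine type by using several spherical sheaves.

Addington and Takahashi \cite{at} lifted Nakajima's action to derived categories when $\operatorname{Pic}(X) = \Z h$, $S = \O_X$, and $c_1(G) = h$, in the framework of Cautis, Kamnitzer, and Licata \cite{ckl}. They suggested doing the same for Yoshioka's action.

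We do so here, with no restriction on the Picard group, the type of the Cartan matrix, or the degree. Without minimality one meets non-primitive Mukai vectors $u$ and singular moduli spaces, so the categories that we use are P\u{a}durariu and Toda's reduced \emph{quasi-BPS categories} $\TT(u)_w$, for $w \in \Z$ \cite{pt_k3}. If $u$ is primitive then
\[ \TT(u)_w = D(M(u), \beta^w), \]
where $M(u)$ is the holomorphic symplectic variety of stable objects for a generic stability condition, and $\beta$ is the Brauer class that obstructs a universal object. If $u^2 > 0$ and $w$ is prime to the divisibility of $u$, then $\TT(u)_w$ is a smooth, proper category that plays the role of a crepant resolution. The choice of generic stability condition does not matter, by Halpern-Leistner \cite{hl} and \cite{pt_k3}.

\begin{mainthm*}
Let $X$ be a complex projective K3 surface with algebraic Mukai lattice $\Lambda$. Let $S_1, \dots, S_n$ be pairwise non-isomorphic spherical objects that are stable of the same phase for some Bridgeland stability condition. Let $s_i$ be their Mukai vectors, let $L = \Lambda \cap \sum \Q s_i$, and let $\g$ be the Kac--Moody algebra with Cartan matrix $c_{ij} = \chi(S_i,S_j)$.

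Take any $v \in \Lambda \setminus L$, and any integer $w$ prime to the divisibility of $v$ in $\Lambda/L$. Then, after replacing $v$ with $-v$ if necessary, the categories
\[ \TT(u)_{w - u^2/2}, \qquad u = v + \alpha_1 s_1 + \dots + \alpha_n s_n, \qquad \alpha \in \Z^n, \]
carry a categorical $\g$ action: they form an integrable 2-representation of the Khovanov--Lauda--Rouquier 2-category of $\g$.
\end{mainthm*}

The sign of $v$ is only a matter of labeling, since the shift functor identifies $\TT(u)_w$ with $\TT(-u)_w$. The theorem becomes false if we drop the hypothesis on $v$ or the hypothesis on $w$, as we show in \S\ref{sec_examples}.

In the situation of \cite{at}, we get the same untwisted categories and the same correspondences. The twistor deformations used there serve to produce natural transformations satisfying the nil affine Hecke relations. We construct the natural transformations directly, so no deformation appears. In general, our functors come from correspondences between stacks that include unstable objects.

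Here are two cases in which every category comes from a smooth variety.

\begin{maincor*} \
\begin{enumerate}
\item[(a)] Let $s, v \in \Lambda$ with $s^2 = -2$, and suppose that $u_k = v + ks$ is primitive for all $k$. Then for any $w$, the categories $D(M(u_k), \beta^{w - u_k^2/2})$ carry a categorical $\mathfrak{sl}_2$ action.
\item[(b)] Let $C_1, \dots, C_n \subset X$ be any distinct smooth rational curves, and let $\g$ have Cartan matrix $-C_i \cdot C_j$. Then for any $N$, the categories
\[ D\big(\Hilb^{N + (\sum \alpha_i C_i)^2/2}(X)\big), \qquad \alpha \in \Z^n, \]
carry a categorical $\g$ action.
\end{enumerate}
\end{maincor*}
\noindent Part (b) should be compared with DeHority's actions of Lorentzian Kac--Moody algebras on the cohomology of Hilbert schemes \cite{dehority}.

The closest work in higher rank is Cautis, Kamnitzer, and Licata's geometric action on quiver varieties for graphs without multiple edges \cite{ckl_quiver}. Cautis \cite{cautis} showed that such actions satisfy the quiver Hecke relations modulo certain ``transient'' maps. We obtain the relations exactly, by a calculation in the categorical Hall algebra of Porta and Sala \cite{ps} that imitates Varagnolo and Vasserot's calculation with constructible sheaves \cite{vv}. The device of rescaling the crossings weight by weight is taken from \cite{cautis}. For the commutator relation we use the same auxiliary space as Addington and Takahashi, and we follow Zhao \cite{zhao1, zhao2} in treating it as a derived blow-up.

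To handle unstable objects we use the \emph{limit categories} of P\u{a}durariu and Toda \cite{pt_limit}. They proved functoriality and decomposition theorems for these categories, which Toda extended to symmetric stacks in \cite{toda_sod}. Toda \cite{toda_dl} has used those theorems to make modifications at points act on quasi-BPS categories of one-dimensional sheaves, and our passage from stacks to moduli spaces follows the same principle.

In \S\S\ref{sec_actions}--\ref{sec_moduli} we recall categorical actions and introduce the stacks and categories. In \S\ref{sec_corr} we construct the functors, and in \S\ref{sec_examples} we give examples and deduce the Corollary. In \S\S\ref{sec_easy}--\ref{sec_comm} we verify four conditions that together prove the Main Theorem. Appendix \ref{appendix} contains what we need about weights of coherent complexes.

\subsection*{Conventions}
Stacks, fiber products, zero loci, and functors are derived. $D(\fX)$ consists of complexes with coherent cohomology, bounded on each quasi-compact open set. We write $\LL$ and $T$ for cotangent and tangent complexes, and $\omega_f = \det \LL_f[\rank \LL_f]$ for a quasi-smooth map $f$. Stability conditions belong to Bridgeland's distinguished component \cite{bridgeland}. The Mukai pairing is $-\chi$.

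For a finite-dimensional representation $V = \bigoplus V_j$ of $\Gm$, we set $|V|_+ = \sum_{j > 0} j \dim V_j$, and we extend this to complexes by taking alternating sums.

\tableofcontents

\section{Categorical Kac--Moody actions} \label{sec_actions}

We use Rouquier's definition \cite{rouquier}, which is equivalent to Khovanov and Lauda's \cite{kl} by Brundan \cite{brundan}. Given a symmetric generalized Cartan matrix $(c_{ij})$, set
\[ Q_{ii} = 0, \qquad Q_{ij}(x,y) = Q_{ji}(y,x) = (x-y)^{-c_{ij}} \quad \text{for } i < j. \]
In this section we regard a triangulated category as a graded linear category with morphism spaces $\bigoplus_k \Hom(C, C'[2k])$. Thus even shifts are suppressed.

\begin{defn} \label{maindef}
A \emph{categorical $\g$ action} consists of:
\begin{itemize}
\item idempotent complete $\C$-linear triangulated categories $\cC_\alpha$ for $\alpha \in \Z^n$, and integers $\lambda_i(\alpha)$ with $\lambda_i(\alpha + e_j) = \lambda_i(\alpha) + c_{ij}$;
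\item exact functors $E_i \colon \cC_\alpha \to \cC_{\alpha + e_i}$, with right adjoints $F_i$;
\item homogeneous natural transformations $x \colon E_i \to E_i$ and $\tau \colon E_i E_j \to E_j E_i$.
\end{itemize}
Write $x_k$ for $x$ acting on the $k$th factor of $E_{i_1} E_{i_2} \cdots$, and $\tau_k$ for $\tau$ acting on the $k$th and $(k+1)$st. We require the \emph{quiver Hecke relations}
\begin{align}
\tau_1 x_2 - x_1 \tau_1 &= x_2 \tau_1 - \tau_1 x_1 = \delta_{i_1 i_2}, \label{qh1} \\
\tau_1^2 &= Q_{i_1 i_2}(x_1,x_2), \label{qh2} \\
\tau_2 \tau_1 \tau_2 - \tau_1 \tau_2 \tau_1 &= \delta_{i_1 i_3} \frac{Q_{i_1 i_2}(x_3,x_2) - Q_{i_1 i_2}(x_1,x_2)}{x_3 - x_1}. \label{qh3}
\end{align}
We also require that the mate $E_j F_i \to F_i E_j$ of $\tau$ be invertible for $i \ne j$, and that on $\cC_\alpha$, with $\lambda = \lambda_i(\alpha)$, the map
\begin{equation} \label{rho}
\begin{aligned}
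\rho \colon E_i F_i &\to F_i E_i \oplus \id^{\oplus \lambda} && \text{if } \lambda \ge 0, \\
\rho \colon E_i F_i \oplus \id^{\oplus -\lambda} &\to F_i E_i && \text{if } \lambda \le 0
\end{aligned}
\end{equation}
be invertible. The components of $\rho$ are the mate of $\tau$, and the counit or unit composed with $1, x, \dots, x^{|\lambda|-1}$.
\end{defn}

Results of Chuang and Rouquier spare us from computing the mates:

\begin{lem} \label{criterion}
Data as in Definition \ref{maindef} give a categorical $\g$ action if they satisfy the following conditions.
\begin{enumerate}
\item[(i)] Each $\Hom(C,C'[k])$ is finite-dimensional, and vanishes for $k \ll 0$. For each $\alpha$ and $i$, only finitely many $\cC_{\alpha + k e_i}$ are non-zero.
\item[(ii)] An even shift of $F_i$ is left adjoint to $E_i$.
\item[(iii)] The quiver Hecke relations hold, and $x$ has degree 2.
\item[(iv)] The two sides of \eqref{rho} are abstractly isomorphic, up to even shifts of the summands.
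\end{enumerate}
\end{lem}
\begin{proof}
By \cite[Thm.~5.25]{rouquier}, if the $E_i$ and $F_i$ are locally nilpotent, the quiver Hecke relations hold, and the maps $\rho$ are invertible, then the mates for $i \ne j$ are invertible too. So we fix $i$, drop it from the notation, and study $\rho$. We use \cite[Thm.~5.27]{cr}, in the nil Hecke form \cite[Thm.~5.22]{rouquier}. It says that $\rho$ is invertible for biadjoint exact functors on an Abelian category with finite-length objects, finite-dimensional Homs, and a weight decomposition, provided that \eqref{qh1}--\eqref{qh3} hold, $x$ is locally nilpotent, and the Grothendieck group is a locally finite $\mathfrak{sl}_2$-module with the given weights.

Fix an object $C$. The sum $C' = \bigoplus_{a,b} E^a F^b C$ is finite by (i), and by (iv) the additive category $\mathcal V$ that it generates under summands is preserved by $E$ and $F$. Let $R$ be the graded endomorphism ring of $C'$. Consider the finite-dimensional right $R$-modules that are killed by $R_k$ for $k \gg 0$, viewed as contravariant functors on $\mathcal V$. Precomposition with $E$ and $F$ gives biadjoint exact endofunctors of this Abelian category. With the weights and $\tau$ negated, they satisfy the hypotheses just listed, and their map $\rho$ is precomposition with ours. Thus all of these modules take $\rho_C$ to an isomorphism.

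Because $R$ is bounded below, its graded Jacobson radical $J$ contains $R_k$ for $k \gg 0$, so $R/J$ is such a module. Hence $\Hom(\rho_C, C')$, which is a homogeneous map of finitely generated graded projective modules, is invertible modulo $J$. By Nakayama's lemma it is invertible, and so is $\rho_C$.
\end{proof}

\section{Harder--Narasimhan stratification of moduli stacks} \label{sec_moduli}

Fix the data of the Main Theorem, and let $\sigma = (Z,\cP)$ be the stability condition. Rotate it so that the $S_i$ have phase 0. Stability is an open condition and $v \notin L$, so after a small perturbation preserving $\imag Z(s_i) = 0$, we may assume that $Z$ takes values in $\Q + \Q\sqrt{-1}$ and that $\imag Z(v) \ne 0$. We choose the sign of $v$ so that $\imag Z(v) > 0$. Throughout, $u = v + \sum \alpha_i s_i$ and $\lambda_i(\alpha) = \chi(s_i,u)$.

Let $\cA = \cP(0,1]$. Let $\fN(u)$ be the stack of objects of $\cP(0,1)$ with Mukai vector $u$, and let $\fM_\sigma(u) \subset \fN(u)$ be the semistable locus. We use the following standard facts; see \cite{toda_k3}, \cite[\S7]{ahlh}, \cite[\S6]{hl_instab}, and \cite[\S4]{hl}. The stack $\fN(u)$ is quasi-smooth with affine diagonal, and its tangent complex at $G$ is $\RHom(G,G)[1]$. The open substack $\fM_\sigma(u)$ is of finite type and has a proper good moduli space. The Harder--Narasimhan strata are $\Theta$-strata of finite type, and $\fN(u)$ is an increasing union of open substacks, starting from $\fM_\sigma(u)$ and adding one closed stratum at a time. Finally, if $\sigma'$ is a rational stability condition close to $\sigma$ and generic for $u$, then $\fM_\sigma(u)$ is built from $\fM_{\sigma'}(u)$ in the same way, by adding finitely many strata whose $\sigma'$-Harder--Narasimhan factors all have the same $\sigma$-phase.

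Let $B = \Spec \C[\epsilon]$ with $\epsilon$ in degree $-1$. Each component of the derived Picard stack of $X$ is $B \times B\Gm$, so the determinant gives a map $\fN(u) \to B$, whose derivative is the trace $\Ext^2(G,G) \to \C$ \cite{stv}. The \emph{reduced stack} $\fN(u)^\red$ is the fiber over the closed point of $B$. It is quasi-smooth, with the same underlying classical stack. \bigskip

Let $d$ be the divisibility of $v$ in $\Lambda/L$, and complete $v/d$ to a basis of $\Lambda/L$. Define $\delta \colon \Lambda \to \Lambda/L \to \mathbb R$ by sending $v/d$ to $w/d$, and the other basis vectors to numbers that together with 1 are linearly independent over $\Q$. Since $\gcd(w,d) = 1$, we have $\delta^{-1}(\Z) = L + \Z v$. In particular,
\begin{equation} \label{generic}
0 < \imag Z(u') < \imag Z(v) \quad \Longrightarrow \quad \delta(u') \notin \Z.
\end{equation}

Let $\fX \subset \fN(u)^\red$ be open. A map $\nu \colon B\Gm \to \fX$ is a graded object $G = \bigoplus G_j$, with $G_j$ in weight $j$, and we set
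\begin{equation} \label{b1}
b(\nu) = \sum_j j\,\delta(G_j) + \frac12 \sum_{j,k} \min(j,k)\,\chi(G_j,G_k).
\end{equation}
For $C \in D(\fX)$, Appendix \ref{appendix} defines a \emph{top weight} $h_C(\nu) \in \Z \cup \{-\infty\}$. If $C$ is perfect, it is just the largest weight of $\nu^* C$.

\begin{defn}
$\cW(\fX) \subset D(\fX)$ is the full subcategory of objects $C$ with $h_C(\nu) \le b(\nu)$ for all $\nu$. In Definition \ref{maindef} we take $\cC_\alpha = \cW(\fN(u)^\red)$.
\end{defn}

Because $|\nu^* \LL_\fX|_+ = -\sum_{j>k} (j-k) \chi(G_j,G_k)$, we can also write
\begin{equation} \label{b2}
b(\nu) = \tfrac12 |\nu^* \LL_\fX|_+ + \sum_j j \big( \delta(G_j) + \tfrac12 \chi(u,G_j) \big),
\end{equation}
so $\cW(\fX)$ is a limit category in the sense of \cite{pt_limit, toda_sod}. If $\fX = \fM_{\sigma'}(u)^\red$ with $\sigma'$ generic, then the class of each $G_j$ is proportional to $u$. So the category depends only on the integer $\delta(u) + \frac12 \chi(u,u) = w - u^2/2$, and it is the reduced quasi-BPS category $\TT(u)_{w - u^2/2}$. The reader may take this as the definition. If $u$ is primitive, then $\fX$ is a $\Gm$-gerbe over $M(u)$, and the condition says that scalar automorphisms act with weight $w - u^2/2$.

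\begin{prop} \label{W_is_T}
Restriction is an equivalence $\cW(\fN(u)^\red) \to \TT(u)_{w - u^2/2}$.
\end{prop}
\begin{proof}
For every stratum that we add in going from $\fM_{\sigma'}(u)$ to $\fM_\sigma(u)$ and then to $\fN(u)$, the first Harder--Narasimhan factor satisfies the inequalities in \eqref{generic}. Apply Proposition \ref{app_magic} to each stratum in turn, and pass to the limit.
\end{proof}

\section{Correspondences and line bundles} \label{sec_corr}

\subsection*{The unreduced stacks}

\begin{lem} \label{hecke}
For a finite-dimensional vector space $V$ and an exact triangle $V \otimes S_i \to G \to G'$, the following are equivalent:
\begin{enumerate}
\item[(a)] $G$ and $G'$ lie in $\cP(0,1)$.
\item[(b)] $G \in \cP(0,1)$, and $V \to \Hom(S_i,G)$ is injective.
\item[(c)] $G' \in \cP(0,1)$, and $V^\vee \to \Ext^1(G',S_i)$ is injective.
\end{enumerate}
\end{lem}
\begin{proof}
The object $S_i[1]$ is simple in $\cA$, and $\cP(0,1)$ consists of the objects of $\cA$ with no non-zero subobject in $\cP(1)$. If $G' \in \cP(0,1)$, then the injectivity in (c) says that $G' \to V \otimes S_i[1]$ is surjective in $\cA$, that is, that $G$ is a subobject of $G'$. So (a) and (c) are equivalent. If $G \in \cP(0,1)$, then $G'$ is an extension of $V \otimes S_i[1]$ by $G$. A subobject of $G'$ lying in $\cP(1)$ meets $G$ trivially, so it is a splitting of the extension over some $V' \otimes S_i[1]$. Such a splitting exists exactly when $V'$ maps to zero in $\Hom(S_i,G)$, so (a) and (b) are equivalent.
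\end{proof}

For a perfect complex $K$ of amplitude $[0,1]$, let $\P(K)$ classify line bundles $\ell$ with a map $\ell \to K$ that is non-zero at every point. If $K = [K^0 \to K^1]$, this is the zero locus of a section of $K^1 \otimes \ell^{-1}$ on $\P(K^0)$. It is proper and quasi-smooth over the base, with relative tangent complex $\cone(\O \to K \otimes \ell^{-1})$.

By Serre duality and comparison of phases, the complexes
\[ K_i(G) = \RHom(S_i,G), \qquad K'_i(G) = \RHom(G,S_i)[1] = K_i(G)^\vee[-1] \]
on $\fN(u)$ have amplitude $[0,1]$. Their ranks are $\lambda = \chi(s_i,u)$ and $-\lambda$. Consider the correspondence
\[ \begin{tikzcd}
& P \ar[swap]{dl}{q} \ar{dr}{p} & \\ \fN(u) & & \fN(u + s_i)
\end{tikzcd} \]
that classifies triangles $\ell \otimes S_i \to G \to G'$ with $G' \in \fN(u)$ and $G \in \fN(u+s_i)$. By Lemma \ref{hecke}, $p$ identifies $P$ with $\P(K_i)$, with tautological line bundle $\ell$, and $q$ identifies it with $\P(K'_i)$, with tautological line bundle $\ell^{-1}$. We define
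\[ \sE_i = p_*(\ell^{\lambda+1} \otimes q^*(-)), \qquad \sF_i = (\det K_i)^{-1} \otimes q_*(\ell^{-1} \otimes p^*(-)). \]
These functors make sense on $\QCoh$ and preserve $D$. Since $\det K_i(G) = \det K_i(G') \otimes \ell^2$, we have
\begin{equation} \label{omegas}
\det \LL_p = \det \LL_q = \ell^\lambda \otimes \det K_i(G')^{-1}.
\end{equation}
The ranks of $\LL_p$ and $\LL_q$ are $\lambda+1$ and $-\lambda-1$, so by Grothendieck duality,
\begin{equation} \label{adjoints}
\sF_i[-\lambda-1] \ \dashv\ \sE_i \ \dashv\ \sF_i[\lambda+1].
\end{equation}
In Definition \ref{maindef} we take
\begin{equation} \label{shift}
E_i = \sE_i \big[ \textstyle\sum_{j<i} c_{ij} \alpha_j \big],
\end{equation}
and let $F_i$ be its right adjoint. The only purpose of the shift is to give $\tau$ even degree.

\subsection*{The reduced stacks}

The determinant is multiplicative in triangles, and that of $\ell \otimes S_i$ is constant up to a line bundle from the base. So the two maps $P \to B$ agree, and we get a correspondence $P^\red$ between the reduced stacks. We define functors on the reduced stacks by the same formulas, and \eqref{adjoints} still holds. Our natural transformations will be constructed on the unreduced stacks, and transferred by the next proposition.

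\begin{prop} \label{reduce}
There is a way of taking natural transformations between composites of the $\sE_i$ and $\sF_i$ on the unreduced stacks to natural transformations between the same composites on the reduced stacks, which is linear and respects degrees, identities, and horizontal and vertical composition.
\end{prop}
\begin{proof}
Because $v \notin L$, there is a $G_0 \in D(X)$ with $\chi(G_0,s_i) = 0$ for all $i$ and $\chi(G_0,v) \ne 0$. Serre duality gives a unit and a counit
\[ \id \to \RHom(G_0,-) \otimes G_0[2] \to \id[2], \]
whose composite is a class $\kappa \in \Ext^2(\O_\Delta,\O_\Delta)$. For any object $G$, the trace of $\kappa_G \in \Ext^2(G,G)$ is an alternating sum over dual bases of $\Ext^*(G_0,G)$ and $\Ext^*(G,G_0)$, so it is $\pm\chi(G_0,G)$. In particular $\kappa_{S_i} = 0$.

Now $\kappa$ deforms the kernel $\O_\Delta$ over $B$, giving a family of autoequivalences $\Phi_b$ of $D(X)$, and we may fix isomorphisms between the families $\Phi_b(S_i)$ and the constant families $S_i$. Consider
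\[ B \times \fN(u)^\red \to \fN(u), \qquad (b,G) \mapsto \Phi_b(G). \]
This map is the identity on classical stacks, and it is an isomorphism on tangent complexes because $\chi(G_0,u) \ne 0$. So it is an isomorphism. Applying $\Phi_b$ to triangles gives an isomorphism $B \times P^\red \cong P$, compatible with $p$, $q$, $\ell$, and $K_i$.

Let $\iota \colon \fN^\red \to \fN$ be the inclusion and $r \colon \fN \to \fN^\red$ the resulting projection. By base change, our functors commute with $\iota^*$ and $r^*$, compatibly with $\iota^* r^* = \id$. Thus $f \mapsto \iota^* f\, r^*$ has the required properties.
\end{proof}

\section{Some examples} \label{sec_examples}

The proof of the Main Theorem does not depend on this section.

\subsection*{Minimal degree}
Suppose that $\imag Z(v)$ is the smallest positive value of $\imag Z$. Then every object of $\fN(u)$ is stable, so our functors are given by line bundles on correspondences between the varieties $M(u)$ themselves. This happens for Yoshioka's sheaves of minimal degree relative to rigid slope-stable bundles $S_i$ of equal slope \cite{yoshioka2}, if we tilt at the slope of the $S_i$.

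In particular, let $\operatorname{Pic}(X) = \Z h$, $S_1 = \O_X$, and $u = (r,h,s)$. The objects of $\fN(u)$ are stable sheaves if $r \ge 0$, and shifted duals of stable sheaves if $r < 0$, which is the convention for negative ranks in \cite{at}. Taking $w = h^2/2$ gives $w - u^2/2 = rs$. Since $\beta^r = 1$, the categories are the untwisted ones of \cite{at}.

\subsection*{Proof of the Corollary}
For (a), every class of square $-2$ is represented by a stable object for generic $\sigma$ \cite[Thm.~2.15]{bm}, and the hypothesis says that $d = 1$.

For (b), the sheaves $\O_{C_i}(-1)$ have Mukai vectors $(0,C_i,0)$. They are stable of phase $\frac12$ for a large polarization and zero $B$-field \cite[\S6]{toda_k3}. Take $v = (1,0,1-N)$, so $d = 1$. The moduli space of sheaves with Mukai vector $(1, \sum \alpha_i C_i, 1-N)$ is the stated Hilbert scheme, and it is fine.

\subsection*{We cannot allow $v \in L$}
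Take $n = 1$ and $v = s_1$. The stable objects $S_1[1]$ and $S_1$ and the zero object give three moduli spaces, all points, of weights $-2$, $2$, and $0$. In a categorical action we would have $EF \cong \id^{\oplus 2}$ in weight 2, so the graded endomorphism ring of $F(\C)$ would be two-dimensional. But in $D(\text{point})$ such a dimension is always a square.

\subsection*{We cannot allow $\gcd(w,d) > 1$}
Take $S_1 = \O_X$ and $v = 2\,v(\O_X(h))$ with $h$ primitive and ample, so $d = 2$, and let $w$ be even. The category attached to $v$ contains a character of $\mathrm{GL}_2$ supported at $\O_X(h)^{\oplus 2}$, whose Ext algebra $\Sym(\mathfrak{sl}_2[-2])^{\mathrm{GL}_2}$ is infinite-dimensional. The vectors $v \pm s_1$ are primitive, so Ext algebras in the two adjacent categories are finite-dimensional. But $\chi(s_1,v) > 0$, so in a categorical action the identity would be a summand of $EF$, and $F$ would be faithful.

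\section{Straightforward conditions} \label{sec_easy}

\begin{prop}
The functors $E_i$ and $F_i$ preserve the categories $\cW(\fN(u)^\red)$.
\end{prop}
\begin{proof}
A map $\nu \colon B\Gm \to P^\red$ is a graded triangle $\ell \otimes S_i \to G \to G'$. Let $t$ be the weight of $\ell$, and let $\chi_j = \chi(S_i,G'_j)$, so $\lambda = \sum \chi_j$. From \eqref{b1} and $\delta(s_i) = 0$ we get
\[ b(p\nu) - b(q\nu) = t + \sum \min(j,t)\,\chi_j. \]
From the descriptions of $p$ and $q$ as projectivizations we get
\[ |\nu^* \LL_p|_+ = \sum_{j<t} (t-j) \chi_j, \qquad |\nu^* \LL_q|_+ = -\sum_{j>t} (j-t) \chi_j. \]
The line bundles in $\sE_i$ and $\sF_i$ have weights $(\lambda+1)t$ and $-t - \sum j \chi_j$. Thus
\begin{align*}
b(q\nu) + (\lambda+1)t - |\nu^* \LL_p|_+ &= b(p\nu), \\
b(p\nu) - t - \textstyle\sum j\chi_j - |\nu^* \LL_q|_+ &= b(q\nu),
\end{align*}
and the claim follows from Lemma \ref{app_h}(a) and (b).
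\end{proof}

\begin{prop}
Conditions (i) and (ii) of Lemma \ref{criterion} hold.
\end{prop}
\begin{proof}
By Proposition \ref{W_is_T} we can compute Homs on $\fM_{\sigma'}(u)^\red$. The sheaf Hom between two objects is bounded below with coherent cohomology, and there is a proper good moduli space, which gives the first part of (i). If $\fM_{\sigma'}(u)$ is non-empty, then $u$ is a multiple of the class of a stable object, by a factor dividing $d$, so $u^2 \ge -2d^2$. Since $(u + ks_i)^2 \to -\infty$ as $|k| \to \infty$, we get the second part. Condition (ii) is \eqref{adjoints}.
\end{proof}

By Proposition \ref{reduce}, it is enough to prove (iii) and (iv) for the functors on $\QCoh$ of the unreduced stacks. We work there for the next two sections.

\section{Quiver Hecke condition (iii)} \label{sec_hecke}

\begin{thm}[Implies condition (iii)] \label{thm_hecke}
There are natural transformations $x$ of degree 2 and $\tau$ of even degree that satisfy \eqref{qh1}--\eqref{qh3}.
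\end{thm}

\subsection*{The Hall category}

Let $\fS$ be the stack of objects of $\cP(0)$. Pulling back and pushing forward through the stack of exact sequences $H' \to H \to H''$ gives a monoidal product $*$ on $\QCoh(\fS)$, with the first factor placed on $H'$. In the same way, the stack of triangles $H \to G \to G'$ with $H \in \fS$ and $G, G' \in \fN$ makes $\QCoh(\fS)$ act on the categories $\QCoh(\fN(u))$; compare \cite{ps, dps}. For fixed Mukai vectors the pushforwards are along representable maps of finite type, so associativity follows from base change. The one point to check is that for $H' \subset H$, the cone on $H' \to G$ lies in $\fN$, which holds because it is a subobject of $G'$ in $\cA$.

The point $S_i$ is open and closed in $\fS$, and forms a substack $\fS_i \cong B \times B\Gm$, where we identify $\Ext^2(S_i,S_i)$ with $\C$ by the trace. The functor $\sE_i$ is the action of $\C \boxtimes \ell^{\lambda+1} \in D(\fS_i)$, where $\C$ is the skyscraper sheaf on $B$. We have
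\[ \Ext^*_B(\C,\C) = \C[x], \qquad \deg x = 2, \]
and this is our $x$. We will construct $\tau$ and check the relations in $\QCoh(\fS)$.

For a word $\bi = (i_1,\dots,i_r)$, let $Y_\bi$ be the stack of filtered objects $0 = H_0 \subset \dots \subset H_r = H$ with $\mathrm{gr}_k \in \fS_{i_k}$. There is a quasi-smooth map $g \colon Y_\bi \to B^r \times B\Gm^r$ and a proper representable map $\pi \colon Y_\bi \to \fS$. On $\fN(u)$, the functor $\sE_{i_1} \cdots \sE_{i_r}$ is the action of
\[ A_\bi = \pi_* g^*(\C \boxtimes L_\bi), \qquad L_\bi = \bigotimes_k \ell_k^{\,\chi(s_{i_k},u) + 1 + \sum_{l>k} c_{i_k i_l}}. \]
Given a second word $\bj$, call a permutation $\zeta$ \emph{admissible} if $j_{\zeta(k)} = i_k$ for all $k$, and set
\[ \deg \zeta = -\sum_{k<l,\ \zeta(k) > \zeta(l)} c_{i_k i_l}. \]
Exchanging adjacent letters $i \ne j$ changes the total shift in \eqref{shift} by $\pm c_{ij}$. So for fixed $\bi$ and $\bj$ all these degrees have the same parity, and they become even once the shifts are included. We quote degrees without the shifts, but we include the shifts when forming products of morphisms, so that no Koszul signs arise.

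\begin{prop} \label{mackey}
The graded $\C[x_1,\dots,x_r]$-bimodule $\Hom^*(A_\bi,A_\bj)$ has a filtration with one subquotient for each admissible $\zeta$. That subquotient is free of rank 1 on either side, on a generator $e$ of degree $\deg \zeta$ with $e x_k = x_{\zeta(k)} e$. If $\bi = \bj$, then the piece for $\zeta = 1$ is a submodule.
\end{prop}
\begin{proof}
Let $W = Y_\bi \times_\fS Y_\bj$, which classifies objects $H$ with two filtrations $H_\bullet$ and $H'_\bullet$. For $U, U' \in D(B^r)$, adjunction and base change give
\begin{multline} \label{steinberg}
\RHom\big(\pi_* g^*(U \boxtimes L_\bi),\ \pi_* g^*(U' \boxtimes L_\bj)\big) \\
= \RHom_W\big(\mathrm{pr}_1^*\, g^*(U \boxtimes L_\bi),\ \mathrm{pr}_2^!\, g^*(U' \boxtimes L_\bj)\big).
\end{multline}

\paragraph{Step 1:} Stratify $W$ by relative position. \smallskip

For each $l$, take the zero locus of the map $H_1 \to H/H'_l$, and inside it the open set where $H_1 \to H'_l/H'_{l-1}$ is non-zero, hence an isomorphism. These locally closed substacks stratify $W$, and their normal complexes are $\RHom(H_1, H/H'_l)$. On the $l$th one, $H/H_1$ inherits two filtrations of length $r-1$. To recover $H$ and its filtrations we need an extension of $H/H_1$ by $H_1$ with a splitting over $H'_{l-1}$. So the stratum is the total space of $\RHom(H/H'_l, H_1)[1]$ over $\fS_{i_1} \times W'$, where $W'$ is the analogue of $W$ for the shorter words.

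By induction we get a stratum $\iota \colon Y_\zeta \to W$ for each admissible $\zeta$, and the stratum for $\zeta = 1$ is closed. The normal complex $N$ of $Y_\zeta$ is an iterated extension of the complexes $\RHom(\mathrm{gr}_k,\mathrm{gr}_l)$ with $k < l$ and $\zeta(k) < \zeta(l)$. The map $g_\zeta \colon Y_\zeta \to B^r \times B\Gm^r$ is a tower of total spaces of perfect complexes, built from $\RHom(\mathrm{gr}_l,\mathrm{gr}_k)[1]$ for the same pairs. Thus both $N$ and the linear functions on the fibers of $g_\zeta$ have characters $\ell_l/\ell_k$ with $l > k$. No non-empty product of these characters is trivial. So the $\Gm^r$-invariant part of $g_{\zeta*} \Sym^a N$ is $\O_{B^r}$ if $a = 0$, and zero if $a > 0$.

\paragraph{Step 2:} Restrict the second argument of \eqref{steinberg} to $Y_\zeta$. \smallskip

Both $g_\zeta$ and $g \colon Y_\bj \to B^r \times B\Gm^r$ are quasi-smooth. Renumbering the factors by $\zeta$, we get
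\[ \iota^! \mathrm{pr}_2^!\, g^*(U' \boxtimes L_\bj) = g_\zeta^*(\zeta^* U' \boxtimes \zeta^* L_\bj) \otimes \omega_{g_\zeta} \otimes \omega_g^{-1}. \]
The pieces of the tangent complex of $g$ that do not occur for $g_\zeta$ are $\RHom(\mathrm{gr}_l,\mathrm{gr}_k)[1]$ with $k > l$ and $\zeta(k) < \zeta(l)$. Taking the product over these pairs, we have
\[ \omega_{g_\zeta} \otimes \omega_g^{-1} = \bigotimes (\ell_k/\ell_l)^{-c_{i_k i_l}} [-\deg \zeta], \qquad
\zeta^* L_\bj = L_\bi \otimes \bigotimes (\ell_k/\ell_l)^{c_{i_k i_l}}. \]
So the restriction is $g_\zeta^*(\zeta^* U' \boxtimes L_\bi)[-\deg \zeta]$.

\paragraph{Step 3:} Filter \eqref{steinberg} by local cohomology along the strata. \smallskip

The local cohomology of a bounded below complex $C$ along $Y_\zeta$ has an exhaustive increasing filtration with pieces $\iota_*(\Sym^a N \otimes \iota^! C)$, for $a \ge 0$ \cite[Ch.~9, \S5]{gr}. The pieces are uniformly bounded below and the first argument of \eqref{steinberg} is pseudo-coherent, so $\RHom$ commutes with the colimit. By Steps 1 and 2, only $a = 0$ contributes, and its contribution is
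\[ \RHom_{B^r}(U, \zeta^* U')[-\deg \zeta], \]
naturally in $U$ and $U'$. Now take $U = U' = \C$. The connecting maps between different strata vanish by parity, and naturality gives the bimodule structure.
\end{proof}

In particular, all of these Hom modules are free over the polynomial ring, so non-zero polynomials give non-zero endomorphisms of $A_\bi$.

\subsection*{Two equal letters}

By Proposition \ref{mackey}, $\End^{-2}(A_{ii})$ is spanned by one element $\tau$, and $\tau^2 = 0$ for degree reasons. The identity commutes with $x_1$, so it maps to zero in the quotient indexed by the transposition, and hence generates the submodule indexed by $\zeta = 1$. Thus
\[ \tau x_2 - x_1 \tau = c, \qquad x_2 \tau - \tau x_1 = c' \]
for scalars $c, c'$. Computing $\tau x_1 x_2 = \tau x_2 x_1$ in two ways gives $(c - c')(x_1 - x_2) = 0$, so $c = c'$.

If $c$ were zero, then $\End^0(A_{ii}) = \langle 1, \tau x_1, \tau x_2 \rangle$ would be a local ring. But $A_{ii}$ is decomposable, as follows. The fiber of $Y_{ii}$ over the closed point of $B^2$ is a thickening of $\P^1/\mathrm{GL}_2$, whose structure sheaf has $\mathcal H^0 = \O$ and $\mathcal H^{-1} = \ell_2/\ell_1$. Up to a power of the determinant, $L_{ii}$ is $\ell_1/\ell_2 = \Omega_{\P^1}$. So the cohomology sheaves of $A_{ii}$ are two copies of one character of $\mathrm{GL}_2$, supported at $S_i^{\oplus 2}$, in degrees $1$ and $-1$. The Ext algebra of this sheaf is $\Sym(\mathfrak{gl}_2[-2])^{\mathrm{GL}_2}$, which vanishes in degree 3, so $A_{ii}$ splits.

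Thus we can rescale $\tau$ to make $c = 1$, giving \eqref{qh1} and \eqref{qh2}.

\subsection*{Two different letters}

Let $i < j$ and $m = -c_{ij} = \dim \Ext^1(S_i,S_j)$. By Proposition \ref{mackey}, $\Hom^*(A_{ij},A_{ji})$ and $\Hom^*(A_{ji},A_{ij})$ are free of rank 1, on generators $\tau$ and $\tau'$ of degree $m$ that satisfy \eqref{qh1}, and $\tau' \tau$ is a polynomial in $x_1, x_2$.

\begin{lem}
$\tau'\tau$ is a non-zero multiple of $(x_1 - x_2)^m$.
\end{lem}
\begin{proof}
Pull back to the formal deformation space of $S_i \oplus S_j$. Its ring of functions is a Koszul algebra $R = O[e_1,e_2]$, with $de_k = \mu_k$, over
\[ O = \C[[a_1,\dots,a_m,b_1,\dots,b_m]]. \]
Here $a$ and $b$ are coordinates on $\Ext^1(S_j,S_i)$ and $\Ext^1(S_i,S_j)$, and $\mu$ is a $\Gm^2$-invariant Kuranishi map whose quadratic part is the Yoneda square. By invariance, $\mu_k = a^\top M_k b$ for some matrices $M_k$ over $O$. By Serre duality we can choose coordinates so that $M_1(0) = 1$ and $M_2(0) = -1$.

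The objects $A_{ij}$ and $A_{ji}$ become $O/(b)$ and $O/(a)$. The map from $Y_{ij}$ becomes a map $R \to O/(b)[\epsilon_1,\epsilon_2]$. It sends $e_k$ to $\epsilon_k$, because it does so to first order and the only invariants in $O/(b)$ are constants. Thus $x_1$ and $x_2$ act on $O/(b)$ as the Eisenbud operators of $R$, and we use the same names for those.

Recall that if two $R$-modules are bounded and free over $O$, then $\Ext_R$ between them is computed by $\Hom_O[x_1,x_2]$, with differential induced by $d + x_1 e_1 + x_2 e_2$ \cite{ab}. Since $\Ext^*_O(O/(b),O/(a))$ is one-dimensional, the $\Ext_R$ in each direction is free of rank 1 over $\C[x_1,x_2]$, generated in degree $m$. The supports of $A_{ij}$ and $A_{ji}$ meet only at $S_i \oplus S_j$, so $\tau$ and $\tau'$ pull back to generators.

Let $M = x_1 M_1 + x_2 M_2$. The Koszul resolutions of $O/(b)$ and, up to a shift, $O/(a)$ give the module $\bigwedge^* O^m[x_1,x_2]$ with the operators
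\[ \iota_b + (M^\top a) \wedge \qquad \text{and} \qquad a \wedge {} + \iota_{Mb}, \]
where $\iota$ denotes contraction. The map $\bigwedge^* M^\top$ takes the second operator to the first, and the polynomial map $\det M \cdot (\bigwedge^* M^\top)^{-1}$ goes the other way. Each has a matrix entry equal to 1, while the operators vanish at the origin, so each is a generator. Their composite is $\det M$.

Finally, $\Ext^*_R(O/(b),\C)$ is non-zero and free over $\C[x_1,x_2]$, and $\det M$ acts on it by its value $(x_1 - x_2)^m$ at $a = b = 0$.
\end{proof}

We rescale $\tau'$ so that $\tau'\tau = Q_{ij}(x_1,x_2)$. Then $\tau\tau'\tau = Q_{ji}(x_1,x_2)\tau$, so $\tau\tau' = Q_{ji}(x_1,x_2)$ by freeness, and \eqref{qh2} holds. We make these choices separately for each $\alpha$.

\subsection*{Three letters, not all different}

Write $\partial f = f x_1 - x_3 f$, and let $i \ne j$.

For the words $iii$ and $iij$, Proposition \ref{mackey} shows that $\tau_1\tau_2\tau_1$ and $\tau_2\tau_1\tau_2$ lie in the lowest degree of their Hom module, which is one-dimensional. By \eqref{qh1} and \eqref{qh2}, $\partial$ takes both of them to $-\tau_1\tau_2$. This is not zero. For $iij$, the composite $\tau_2\tau_1\tau_1\tau_2$ is a product of two $Q_{ij}$s. For $iii$, we have $x_2\tau_1\tau_2 - \tau_1\tau_2 x_1 = \tau_2$, which is non-zero by \eqref{qh1}. So the two maps agree. The word $ijj$ is the same, using $f x_3 - x_1 f$ in place of $\partial f$.

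For the word $iji$, relations \eqref{qh1} and \eqref{qh2} give
\[ \partial(\tau_1\tau_2\tau_1) = -Q_{ij}(x_1,x_2), \qquad \partial(\tau_2\tau_1\tau_2) = -Q_{ij}(x_3,x_2), \]
and $\partial f = (x_1 - x_3) f$ for a polynomial $f$. So the two sides of \eqref{qh3} have the same image under $\partial$. They lie in degree $-2c_{ij} - 2$, where the polynomials have codimension 1 by Proposition \ref{mackey}. Since $x_1 - x_3$ does not divide $Q_{ij}(x_1,x_2)$, we see that $\tau_1\tau_2\tau_1$ spans a complement to the polynomials, and that $\partial$ is injective in this degree. So \eqref{qh3} holds.

\subsection*{Three different letters}

Now $\tau_1\tau_2\tau_1$ and $\tau_2\tau_1\tau_2$ are non-zero by \eqref{qh2}, and they lie in a one-dimensional space. So they differ by a factor in $\C^\times$, which we must remove.

Divide $\mathbb R^n$ into unit cubes. A point $\alpha$ and a word with distinct letters determine a monotone edge path across a cube. Each pair $(\tau,\tau')$ belongs to a square, and we are still free to replace it with $(z\tau, z^{-1}\tau')$ without disturbing the relations already proved. That is, we can rescale by a $\C^\times$-valued 2-cochain.

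Fix a cube. Its monotone paths are the vertices of a permutohedron. Name the variables $x$ by their letters rather than their positions, so they commute with every $\tau$, and extend scalars to their fraction field. Along each edge of the permutohedron, $\tau$ and $\tau'/Q_{ij}$ are now inverse isomorphisms. For a 3-cube the permutohedron is a hexagon, and the holonomy around it is the factor in question. These factors form a 3-cochain. The six edges of the hexagon correspond to the six oriented faces of the cube, so rescaling changes the cochain by a coboundary.

For a 4-cube, the boundary of the permutohedron is a 2-sphere made of eight hexagons, one for each facet, and six squares. The squares have trivial holonomy because $\tau_1\tau_3 = \tau_3\tau_1$. The product of the holonomies of all the oriented faces of a sphere is 1, so our cochain is a cocycle. Since $H^3(\mathbb R^n,\C^\times) = 0$, we can rescale it away. This completes the proof of Theorem \ref{thm_hecke}.

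\section{Commutator condition (iv)} \label{sec_comm}

Fix $i$ and drop it from the notation. On $\fN(u)$ we have $EF = \sE\sF[\lambda-1]$ and $FE = \sF\sE[\lambda+1]$, so it remains to prove the following.

\begin{thm}[Implies condition (iv)] \label{thm_comm}
Let $I = \bigoplus_{k=0}^{|\lambda|-1} \id[1 - |\lambda| + 2k]$. Then $\sE\sF \cong \sF\sE \oplus I$ if $\lambda \ge 0$, and $\sF\sE \cong \sE\sF \oplus I$ if $\lambda \le 0$.
\end{thm}

\subsection*{Two lemmas on projectivizations}

Let $K$ be any perfect complex of amplitude $[0,1]$ and rank $r$ on a quasi-smooth stack, and let $p \colon \P(K) \to \fX$ be its projectivization. Let $\gamma_k(K)$ be the degree-$k$ part of the local cohomology of $\Sym K^\vee$ along the zero section. There is an exact triangle and an isomorphism
\begin{equation} \label{serre}
\gamma_k(K) \to \Sym^k K^\vee \to p_* \ell^{-k}, \qquad \gamma_k(K) \cong \det K \otimes (\Sym^{-k-r} K)[-r],
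\end{equation}
compatible with base change, where negative symmetric powers are zero. This is Jiang's generalization of Serre's theorem \cite{jiang}; locally it comes from the Koszul resolution of $\P(K) \subset \P(K^0)$.

Let $\Pi = \P(K) \times_\fX \P(K)$, with diagonal $\Delta$. Let $Q(K)$ classify rank-2 bundles $V$, with a map $V \to K$ that is injective on $H^0$ at every point, and two line subbundles $\ell_1, \ell_2 \subset V$. Let $D$ be the divisor $\ell_1 = \ell_2$, and let $\phi \colon Q(K) \to \Pi$ forget $V$. The next lemma is a form of Zhao's vanishing theorem \cite{zhao2}.

\begin{lem} \label{blowup}
There are exact triangles $\Gamma_k \to R_k \to \phi_* \O(-kD)$ on $\Pi$ for $k \in \Z$, with maps from the $(k+1)$st to the $k$th, such that:
\begin{enumerate}
\item[(a)] The map $\Gamma_k/\Gamma_{k+1} \to R_k/R_{k+1}$ is $\Delta_*$ of $\gamma_k(T_p) \to \Sym^k T_p^\vee$.
\item[(b)] $R_k = \O_\Pi$ for $k \le 0$, and $\Gamma_k = 0$ for $k \ge 2 - r$.
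\end{enumerate}
\end{lem}
\begin{proof}
The diagonal is the zero locus of the natural section $s$ of $T' = \ell_1^{-1} \otimes K/\ell_2$. This complex has amplitude $[0,1]$ and restricts to $T_p$ on the diagonal. Let $\mathcal D$ be the zero locus of $cy - s$, where $y$ is a point of the total space of $T'$ and $c \in \mathbb A^1$. It is affine over $\Pi$. Let $R = \bigoplus R_k$ be its algebra of functions, with $y$ in degree 1 and $c$ in degree $-1$. Then
\[ R[c^{-1}] = \O_\Pi[c^{\pm1}], \qquad R/c = \Delta_* \Sym T_p^\vee, \]
so $R_k = \O_\Pi$ for $k \le 0$. Let $\Gamma = \bigoplus \Gamma_k$ be the local cohomology of $R$ along $y = 0$, and let the transition maps be multiplication by $c$. This gives (a).

A point of $(\mathcal D \setminus \{y = 0\})/\Gm$ consists of a line bundle mapping to $K/\ell_2$ without zeros, which amounts to a $V \supset \ell_2$, together with a lift of $\ell_1 \to K$ to $V$. So this quotient is $Q(K)$, with $D = \{c = 0\}$, which gives the triangles.

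The fibers of $\mathcal D$ over $\mathbb A^1$ are quasi-smooth, so $\mathcal D$ is too, and $R$ has locally bounded coherent cohomology. By Serre vanishing, $\Gamma_k = 0$ locally for $k \gg 0$. Since $T_p$ has rank $r - 1$, the rest of (b) follows from (a) and \eqref{serre}.
\end{proof}

\begin{lem} \label{lefschetz}
Suppose that $r \ge 1$, and write $\Omega = \LL_p$ and $T = \Omega[-1]$. Let $\xi \colon \O[-2] \to T$ be a map whose cone is isomorphic to $K^\vee \otimes \ell[-1]$. Then for $0 \le k < r$, the composite
\[ p_*(\det \Omega \otimes \gamma_k(T)) \to p_*(\det \Omega \otimes \Sym^k T^\vee) \xrightarrow{\ \xi^k\ } p_*(\det \Omega)[2k] \]
is an isomorphism, and both ends are $\O[1 - r + 2k]$.
\end{lem}
\begin{proof}
By \eqref{serre}, we have $p_* \O = \O$, $p_* \ell^j = 0$ for $0 < j < r$, and $p_* \det\Omega = \O[1-r]$. The Euler triangle gives triangles $\bigwedge^j \Omega \to \bigwedge^j K^\vee \otimes \ell^j \to \bigwedge^{j-1} \Omega$, so $p_* \bigwedge^j \Omega = \O[-j]$ for $0 \le j < r$. By \eqref{serre} again,
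\[ \det \Omega \otimes \gamma_k(T) = \textstyle\bigwedge^{r-1-k} \Omega\,[k]. \]
This identifies the two ends. So the composite is a function on $\fX$, and we must show that it is non-zero at each point.

Thus we may replace $\fX$ with a point, and write $K = K^0 \oplus K^1[-1]$. If $r = 1$ then $\xi$ plays no role. If $r \ge 2$ then $p_*$ kills the cone of $\xi$, so $\xi$ is non-zero in $H^1(\Omega) = \C$, and we may take it to be the class of the Euler triangle. Now let the differential of $K$ vary. Our function extends to the vector space $\Hom(K^0,K^1)$. Where the differential is surjective, $\P(K) = \P^{r-1}$ and the first arrow is an isomorphism. There the second arrow is a non-zero multiple of the $k$th power of the hyperplane class
\[ H^{r-1-k}(\Omega^{r-1-k}) \to H^{r-1}(\Omega^{r-1}), \]
so the function is non-zero. The non-surjective maps have codimension at least 2, so it is non-zero everywhere.
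\end{proof}

\subsection*{The exact triangle}

Assume that $\lambda \ge 0$. Write $\fN^-$, $\fN$, and $\fN^+$ for the stacks with Mukai vectors $u - s$, $u$, and $u + s$, and consider the correspondences
\[ \fN^- \xleftarrow{\ q\ } P \xrightarrow{\ p\ } \fN \longleftarrow P^+ \longrightarrow \fN^+. \]
Let $Q$ classify triangles $V \otimes S \to G^+ \to G^-$ with $G^\pm \in \fN^\pm$ and $V$ of rank 2, together with two lines $\ell_1, \ell_2 \subset V$. Set $G_k = \cone(\ell_k \otimes S \to G^+)$ and $\ell'_k = V/\ell_k$. By Lemma \ref{hecke}, $Q$ is both $Q(K')$ over $\fN^-$ and $Q(K)$ over $\fN^+$, with the same divisor $D$. We have a commutative diagram
\[ \begin{tikzcd}[column sep=small]
& Q \ar[swap]{dl}{\phi} \ar{dr}{\psi} & \\
\Pi^- = P \times_{\fN^-} P \ar{dr} & & P^+ \times_{\fN^+} P^+ = \Pi^+. \ar{dl} \\
& \fN \times \fN
\end{tikzcd} \]
By base change, $\sE\sF$ and $\sF\sE$ are the functors with kernels
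\begin{align*}
\cL^- &= (\ell'_1)^{-1} \otimes (\ell'_2)^{\lambda-1} \otimes \det K(G^-)^{-1} && \text{on } \Pi^-, \\
\cL^+ &= \ell_1^{\lambda+1} \otimes \ell_2^{-1} \otimes \det K(G_2)^{-1} && \text{on } \Pi^+.
\end{align*}
On $Q$ we have $\det K(G_2) = \det K(G^-) \otimes (\ell'_2)^2$ and $\O(D) = \ell'_2/\ell_1 = \ell'_1/\ell_2$, so
\[ \phi^* \cL^- = \psi^* \cL^+ \otimes \O(\lambda D). \]

For a complex $C$ on $\Pi^-$, let $\Psi(C)$ be the functor with kernel $C \otimes \cL^-$, so $\Psi(\O) = \sE\sF$. The complex $K$ has rank $\lambda + 2$ on $\fN^+$, so Lemma \ref{blowup}(b) gives $\psi_* \O(\lambda D) = \O$. Thus $\Psi(\phi_* \O_Q) = \sF\sE$. From now on, let $\Gamma_k$, $R_k$, and $\mathcal D$ refer to $K'$ on $\fN^-$, which has rank $2 - \lambda$. We get an exact triangle
\begin{equation} \label{triangle}
\Psi(\Gamma_0) \to \sE\sF \to \sF\sE,
\end{equation}
and $\Gamma_\lambda = 0$. If $\lambda = 0$ we are done.

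\subsection*{Splitting the triangle}

Let $\lambda \ge 1$. We will construct a map $\sE\sF \to I$ whose restriction to $\Psi(\Gamma_0)$ is an isomorphism.

Let $\tilde P$ classify triangles $S' \to G \to G^-$ with $G \in \fN$, $G^- \in \fN^-$, and $S' \in \fS_i = B \times B\Gm$. Then $P$ is the fiber of $\tilde P$ over the closed point of $B$, so
\[ P \times_{\tilde P} P = P \times \Spec \C[t], \qquad \deg t = -2. \]
Let $\theta$ be the map from this stack to $\Pi^-$. Both maps to $\fN$, and the line bundle $\theta^* \cL^-$, come from $\tilde P$. By \eqref{omegas}, the line bundle is the pullback of $\det \LL_p$ from $P$. So
\[ \Psi(\theta_* \O) = p_*(\det \LL_p) \otimes \C[t] \otimes (-) = \id \otimes \C[t][1-\lambda]. \]
We take the map $\sE\sF \to I$ given by $\O \to \theta_* \O$ followed by reduction modulo $t^\lambda$.

This map respects filtrations. Indeed, precompose $\theta$ with the substitution $t \mapsto ct$. The pullback of the section $s$ is trivialized along $c = 0$, so it is canonically divisible by $c$, and we get a $\Gm$-equivariant map $P \times \Spec \C[t,c] \to \mathcal D$. On functions it gives compatible maps
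\[ R_k \to \theta_*(\O_P \otimes t^k \C[t]), \qquad k \ge 0. \]
Along $c = 0$ it is the linear map given by the derivative of $\theta$ normal to the diagonal, namely
\[ \xi \colon \O[-2] = T_{P/\tilde P} \to T_{P/\fN^-} = T_q. \]
By Lemma \ref{blowup}(a), the $k$th graded piece of $\Psi(\Gamma_0) \to I$ is therefore the tensor product with the map
\[ p_*(\det \LL_p \otimes \gamma_k(T_q)) \to p_*(\det \LL_p \otimes \Sym^k T_q^\vee) \xrightarrow{\ \xi^k\ } p_*(\det \LL_p)[2k]. \]

It remains to check the hypotheses of Lemma \ref{lefschetz}. On $P$ we have
\[ \ell^{-1} \otimes K(G^-) = \cone\big(\O \oplus \O[-2] \to \ell^{-1} \otimes K(G)\big). \]
By Serre duality, $\LL_q[-1]$ is the fiber of the projection from this cone to $\O[-1]$. That fiber is $\cone(\O \to \ell^{-1} \otimes K(G)) = T_p$, so $T_q = \LL_p[-1]$. The cone of $\xi$ is the restriction of $T_{\tilde P/\fN^-}$, which is
\[ \RHom(G,S')[1] = K(G)^\vee \otimes \ell[-1]. \]
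So every graded piece is an isomorphism, and \eqref{triangle} splits as required.

\subsection*{The case $\lambda \le 0$}

Exchange $\Pi^-$ with $\Pi^+$, $K$ with $K'$, and $\ell$ with $\ell^{-1}$. Lemma \ref{blowup}(b) now gives $\phi_* \O(-\lambda D) = \O$. The map $P^+ \to \fN$ is the projectivization of $K'$, which has rank $|\lambda|$. By \eqref{omegas}, $\cL^+$ restricts to $\det \LL_{P^+/\fN}$ on the diagonal. The computation just made gives $T_{P^+/\fN^+} = \LL_{P^+/\fN}[-1]$, and the cone of $\xi$ is $\RHom(S',G) = K'(G)^\vee \otimes \ell^{-1}[-1]$. So the same argument applies. This proves Theorem \ref{thm_comm}. Together with Lemma \ref{criterion} and Proposition \ref{W_is_T}, it completes the proof of the Main Theorem.

\appendix

\section{On weights of coherent complexes} \label{appendix}

The results here are variants of the functoriality and decomposition theorems of \cite{pt_limit} and \cite{toda_sod}. We give direct proofs of the forms that we use.

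Let $\fX$ be a quasi-smooth stack, locally of finite type over $\C$ with affine diagonal. Let $\mathbf T$ be a torus and $\nu \colon B\mathbf T \to \fX$ a map. A \emph{chart} at $\nu$ consists of a smooth map $U/\mathbf T \to \fX \times B\mathbf T$ over $B\mathbf T$ with $U$ affine, a fixed point $y \in U$ that induces $\nu$, and an equivariant closed embedding $j \colon U \to Y$ into a smooth affine variety. Charts exist by \cite{ahr, ahhlr}. Let $N$ be the normal bundle of $j$. Cutting by homogeneous functions, we can make the chart \emph{minimal}, meaning that $T_y Y = H^0(\nu^* T_\fX)$ and $N_y = H^1(\nu^* T_\fX)$.

For $C \in D(\fX)$, the complex $j_* C$ is perfect on $Y$. If $\mathbf T = \Gm$, we define
\[ h_C(\nu) = \topwt(j_* C|_y) - |N_y^\vee|_+, \]
where $\topwt$ is the largest weight that occurs in cohomology. Tensoring $C$ with a line bundle adds the weight of the line bundle.

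\begin{lem} \label{app_h} \
\begin{enumerate}
\item[(a)] $h_C(\nu)$ does not depend on the chart. If $p \colon \P(K) \to \fX$ is the projectivization of a complex of amplitude $[0,1]$, then $h_{p^* C}(\nu') = h_C(p\nu')$.
\item[(b)] For $C \in D(\P(K))$, we have $h_{p_* C}(\nu) \le \max \big( h_C(\nu') - |\nu'^* \LL_p|_+ \big)$, where the maximum is over lifts $\nu'$ of $\nu$.
\item[(c)] $h_C(\nu)$ is upper semicontinuous in $\nu$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Suppose that $f \colon U' \to U$ is quasi-smooth, equivariant, and covered by a smooth map $Y' \to Y$ taking $y'$ to $y$. Then $U'$ is locally the zero locus of a section of a bundle $N''$ on $U \times_Y Y'$, and $[N'] = [N] + [N'']$. On the fiber $U \times_Y y$ over $y'$, the section is zero, because it vanishes at the closed point and the ring of functions has $H^0 = \C$. So
\[ j'_* f^* C|_{y'} = j_* C|_y \otimes \Sym(N''^\vee_{y'}[1]), \]
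and the two values of $h$ agree. This proves the second claim. For the first, compare two charts with their fiber product.

(b) On a chart, we may write $K = [K^0 \to K^1]$ with $K^0$ and $K^1$ representations. Push $C$ forward to $\P(K^0) \times Y$, and let $C'$ be the restriction to $\P(K^0) \times y$. Then $j_* p_* C|_y = R\Gamma(C')$. Filter this by local cohomology along the Bia\l ynicki-Birula cells whose normal bundles $N'$ have negative weights. Functions on such a cell have weights $\le 0$, and its contribution is built from sections of $C' \otimes \det N' \otimes \Sym N'$ on the cell. So
\[ \topwt R\Gamma(C') \le \max_z \big( \topwt(C'|_z) - |\Omega_{\P(K^0),z}|_+ \big), \]
where $z$ runs over fixed points. A fixed point with $C'|_z \ne 0$ is a lift $\nu'$, and there $\topwt(C'|_z) = h_C(\nu') + |N_y^\vee|_+ + |K^{1\vee} \otimes \ell|_+$. Since $[\LL_p] = [\Omega_{\P(K^0)}] - [K^{1\vee} \otimes \ell]$, the claim follows.

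(c) The fixed locus of $U$ is smooth over the stack of maps $B\Gm \to \fX$, and the weights of $j_* C$ at fixed points near $y$ are among its weights at $y$.
\end{proof}

Next we recall Halpern-Leistner's window theorem \cite[Thm.~3.3.1 and Prop.~3.2.6]{hl}; see also \cite[\S2]{toda_sod}. Let $\fX$ be quasi-compact, and let $\Sigma \subset \fX$ be a closed $\Theta$-stratum. The points of its center are maps $\vartheta \colon B\Gm \to \fX$, and we fix signs so that the conormal complex has positive weights. Suppose that $H^{-1}(\vartheta^* \LL_\fX)$ always has weights $\ge 0$, and let $\eta = |\vartheta^* \LL_\fX|_+$. For any $e \in \Z$, consider the category of $C \in D(\fX)$ such that, for all $\vartheta$ in the center, $\vartheta^* C$ has weights $\ge e$ and $\vartheta^* C^\vee$ has weights $> -e-\eta$. The theorem says that restriction from this category to $D(\fX \setminus \Sigma)$ is an equivalence.

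In a minimal chart, $\vartheta^* C$ is obtained from $j_* C|_y$ by tensoring with $\C$ over $\Sym(N_y^\vee[1])$. This algebra has weights $\ge 0$, so the lowest weight is unchanged, and equals $-h_C(-\vartheta)$. Since $j_*(C^\vee)$ is a shift of $(j_* C)^\vee \otimes \det N^\vee$, the lowest weight of $\vartheta^* C^\vee$ is $-h_C(\vartheta)$. So the conditions read
\begin{equation} \label{window}
h_C(-\vartheta) \le -e, \qquad h_C(\vartheta) < e + \eta.
\end{equation}

\begin{prop} \label{app_magic}
In the setting of \S\ref{sec_moduli}, let $\fX \subset \fN(u)^\red$ be open and quasi-compact, and let $\Sigma \subset \fX$ be a closed Harder--Narasimhan stratum for $\sigma$ or $\sigma'$, with factors of classes $u_1, \dots, u_k$. If $\delta(u_1) \notin \Z$, then restriction $\cW(\fX) \to \cW(\fX \setminus \Sigma)$ is an equivalence.
\end{prop}
\begin{proof}
Any integers $\vartheta_1 > \dots > \vartheta_k$ make $\Sigma$ a $\Theta$-stratum, whose center consists of direct sums $G$ of semistable objects placed in these weights. The space $H^{-1}(\vartheta^* \LL_\fX) = \Hom(G,G)/\C$ has weights $\ge 0$, because there are no maps from higher phase to lower phase. The Mukai lattice is even, so \eqref{b1} gives $b(\vartheta) \equiv \sum \vartheta_l\, \delta(u_l)$ modulo $\Z$. Increasing $\vartheta_1$ by 1 if necessary, we may assume that $b(\vartheta) \notin \Z$. By \eqref{b2} we have $b(\vartheta) + b(-\vartheta) = \eta$. So with $e = \lceil -b(-\vartheta) \rceil$, condition \eqref{window} becomes
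\begin{equation} \label{strict}
h_C(\pm\vartheta) < b(\pm\vartheta),
\end{equation}
and every object of $\cW(\fX)$ satisfies it. It remains to show that if $C$ satisfies \eqref{strict} and restricts to an object of $\cW(\fX \setminus \Sigma)$, then $h_C(\nu) \le b(\nu)$ for every $\nu$ that lands in $\Sigma$. \bigskip

The Harder--Narasimhan filtration of a graded object is graded. Degenerating to the sum of the factors and using Lemma \ref{app_h}(c), we may assume that $\nu$ is a grading of an object $G$ of the center, commuting with $\vartheta$. Choose a minimal chart for the resulting action of $\Gm^2$, and set
\[ f(t) = h_C(\nu + t\vartheta) - b(\nu + t\vartheta), \]
extended to real $t$ by homogeneity and continuity. We may assume that $j_* C|_y \ne 0$. By \eqref{strict}, $f(t) \to -\infty$ as $t \to \pm\infty$.

Serre duality gives $N_y^\vee = \Hom(G,G)/\C$, and for any representation $V$, the difference $|V|_+ - |V^\vee|_+$ is linear in the cocharacter. So by \eqref{b2},
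\[ f(t) = \topwt(j_* C|_y) - \tfrac12 |T_y^\vee Y|_+ + (\text{an affine function of } t), \]
where weights are taken with respect to $\nu + t\vartheta$. This is piecewise linear with rational break points. Suppose that $f(0) > 0$, and let $t_0$ be the largest number at which $f$ attains its maximum. Then $f(t_0) > 0$, and the slope of $f$ strictly decreases at $t_0$.

Let $\mu$ be a cocharacter that is a positive multiple of $\nu + t_0 \vartheta$. Let $C'$ be the summand of $j_* C|_{Y^\mu}$ whose $\mu$-weight is the top one at $y$. Choose homogeneous coordinates on $Y^\mu$ at $y$, and let $z_1, \dots, z_a$ be those with positive $\vartheta$-weights $n_1, \dots, n_a$. The representation $T_y Y = \Ext^1(G,G)$ is self-dual, so the change in slope at $t_0$ is
\begin{equation} \label{jump}
(\text{largest minus smallest $\vartheta$-weight of } C'|_y) - \textstyle\sum n_l.
\end{equation}

At each point of the support of $C'$ near $y$ we have $h_C(\mu) > b(\mu)$, so the support lies in the preimage of $\Sigma$. Because the chart is minimal, the Zariski cotangent space of that preimage at $y$ has $\vartheta$-weights $\le 0$, so the $z_l$ vanish on it near $y$. Restrict $C'$ to the slice where the other coordinates vanish. We get a non-zero equivariant perfect complex over $\C[[z_1,\dots,z_a]]$ whose cohomology $H$ is finite-dimensional. The Koszul complex gives a spectral sequence from $H \otimes \bigwedge^* \langle z_1,\dots,z_a \rangle$ to the cohomology of $C'|_y$, in which the smallest and largest weights survive. They differ by at least $\sum n_l$. So \eqref{jump} is non-negative, which is a contradiction.
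\end{proof}

\end{document}
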